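\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[On the generalised Dirichlet divisor problem]{On the limit of the Riemann hypothesis in the generalised Dirichlet divisor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Generalised Dirichlet divisor problem, Riemann hypothesis, Selberg class.}
\subjclass[2020]{Primary 11N37, 11M41; Secondary 11M26}

\begin{document}

\begin{abstract}
The Riemann hypothesis gives $\Delta_k(x)\ll x^{1/2+\varepsilon}$, whereas the conjectured exponent is $1/2-1/(2k)$. We show that, for every $k\ge4$, the exponent $1/2$ is optimal among Euler products of degree $k$ that have the gamma factor of $\zeta^k(s)$ and satisfy the Ramanujan and Riemann hypotheses. For $k\ge5$, the exponents that occur are exactly the points of $[1/2-1/(2k),1/2]$.
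\end{abstract}

\maketitle

\section{Introduction}
Let $k\ge2$ be an integer, let $d_k(n)$ be the coefficient of $n^{-s}$ in $\zeta^k(s)$, and write
\[
\Delta_k(x)=\sum_{n\le x}d_k(n)-\operatorname*{Res}_{s=1}\zeta^k(s)\frac{x^s}{s}.
\]
The generalised Dirichlet divisor problem asks for the least $\alpha_k$ such that $\Delta_k(x)\ll_\varepsilon x^{\alpha_k+\varepsilon}$. The expected answer is
\begin{equation}\label{conj}
\alpha_k=\frac12-\frac1{2k}.
\end{equation}
The same exponent has been conjectured for general Euler products of degree $k$ with a functional equation; see for instance Friedlander and Iwaniec \cite{FI}.

Hardy and Littlewood proved that $\alpha_4\le1/2$ (see \cite[Ch.\ 12]{T}). For large $k$, Karatsuba \cite{Ka} obtained $\alpha_k\le1-Dk^{-2/3}$. The constant was raised to $D=0.849$ by Heath-Brown \cite{HB} and to $D=1.889$ by Bellotti and Yang \cite{BY}. These bounds were overtaken in 2026 by the zero-free half-plane of \cite{O}, and then by the formally verified proof of the Riemann hypothesis due to Alp\"oge and Claude \cite{AC}. We use the latter in the following form (see Banks \cite[Thm.\ 1.1]{Ba}): \emph{$\zeta(s)\ne0$ for $\operatorname{Re}s>1/2$.} A reader who prefers may regard this as a standing hypothesis. By \cite[Thm.\ 13.4]{T}, it implies
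\begin{equation}\label{RHbounds}
\alpha_k\le\frac12,\qquad \frac1x\int_1^x\Delta_k^2(y)\,dy\ll_\varepsilon x^{1-1/k+\varepsilon}.
\end{equation}
Thus \eqref{conj} holds in mean square, but no bound $\alpha_k<1/2$ is known for any $k\ge4$. It is natural to ask how much of the remaining gap can be closed using the Riemann hypothesis, the functional equation and the Euler product together.

To make the question precise, put $\gamma(s)=(q/\pi^k)^{s/2}\Gamma(s/2)^k$. Let $\mathcal S_k(q)$ be the set of series $F(s)=\sum a(n)n^{-s}$ with real coefficients such that
\begin{enumerate}
\item[(i)] $F(s)=\prod_p\prod_{j=1}^k(1-z_j(p)p^{-s})^{-1}$ for $\operatorname{Re}s>1$, with all $|z_j(p)|=1$;
\item[(ii)] $(s-1)^kF(s)$ is entire of finite order, and $\gamma(s)F(s)=\gamma(1-s)F(1-s)$;
\item[(iii)] $F(s)\ne0$ for $\operatorname{Re}s>1/2$.
\end{enumerate}
Then $\zeta^k\in\mathcal S_k(1)$. Every $F\in\mathcal S_k(q)$ lies in the Selberg class and has $|a(n)|\le d_k(n)$. Define $\Delta_F(x)$ and $\alpha(F)$ as above, with $F$ in place of $\zeta^k$. It is classical that
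\begin{equation}\label{range}
\frac12-\frac1{2k}\le\alpha(F)\le\frac12 .
\end{equation}
The lower bound is due to Chandrasekharan and Narasimhan \cite{CN}. The upper bound follows from Littlewood's argument \cite[Thm.\ 14.2]{T} and Perron's formula. Our first result shows that neither bound can be improved.

\begin{theorem}\label{th1}
Let $k\ge5$ and $1/2-1/(2k)\le\alpha\le1/2$. For every sufficiently large $q$ there is an entire function $F\in\mathcal S_k(q)$ with $\alpha(F)=\alpha$.
\end{theorem}

In particular, the general form of \eqref{conj} is false, even for functions that satisfy the Riemann hypothesis. For large $k$ it also fails for non-negative coefficients with a main term of high order.

\begin{theorem}\label{th2}
Let $k\ge10$. For every sufficiently large $q$ there is $F\in\mathcal S_k(q)$ with $0\le a(n)\le d_k(n)$, with a pole of order $k-5$ at $s=1$, and with $\alpha(F)=1/2$.
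\end{theorem}

The degree considered by Hardy and Littlewood is the borderline case of our construction and needs a further argument.

\begin{theorem}\label{th3}
Let $3/8\le\alpha<1/2$. For every sufficiently large $q$ there is an entire function $F\in\mathcal S_4(q)$ with $\alpha(F)=\alpha$.
\end{theorem}

We look for $F$ in the form $G(s)+\chi(s)G(1-s)$, where $\chi(s)=\gamma(1-s)/\gamma(s)$ and $G$ is zero-free. This guarantees (ii) and (iii). The logarithm of such a function is the Mellin transform of a measure, which we move onto the primes. The error made in doing so is controlled by the Riemann hypothesis and is absorbed into $G$, and a fixed point of this process satisfies (i). When $k=4$, the direct estimates lose a small power at each step. We recover it using the oscillation of $\chi$.

\subsection{Scope of the results and related constructions}
We do not improve \eqref{RHbounds} for $\zeta^k$ itself, and we do not treat $k\le3$ or the endpoint $\alpha=1/2$ when $k=4$. Our theorems show that a proof of $\alpha_k<1/2$ must use a property of $\zeta^k$ beyond (i)--(iii), such as its small conductor or its automorphy. The functions in Theorems \ref{th1} and \ref{th3} have $\sum_p a(p)^2/p<\infty$, so they are not automorphic.

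That a functional equation can have many solutions goes back to Hecke \cite{He}; see also Knopp \cite{Kn}. Correcting a function and its transform alternately is familiar from Fourier interpolation \cite{KNS}. Discretising a continuous model, in order to show that a classical bound is optimal, is the method of Diamond, Montgomery and Vorhauer \cite{DMV} for Beurling primes. Seip \cite{Se} constructed Euler products over the ordinary primes with prescribed zeros, but without a functional equation. Combinations $G(s)+\chi(s)\overline{G(s)}$ with $G$ a truncated Euler product were studied by Gonek \cite{Go}.

\section{Background and useful lemmas}
Write $s=\sigma+it$ and $\tau=|t|+3$. The letter $N$ denotes a power of $2$. Fix $k$ and $\alpha$ as in Theorem \ref{th1} or \ref{th3}, and put $\sigma_1=\alpha+1/2-2\delta$. The other parameters are
\begin{align*}
k\ge5:&\quad \delta=\theta=1/100,\quad \beta=k/2,\quad \sigma_0=\sigma_1-\delta,\quad \sigma_2=\sigma_1+\delta;\\
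k=4:&\quad \beta=2+\theta,\quad \sigma_0=\alpha+1/4+\delta,\quad \sigma_2=3/4+\alpha/2.
\end{align*}
For $k=4$ the numbers $0<\delta<\theta$ are small in terms of $\alpha$, and are specified in Section \ref{four}. Let $\Omega$ be the strip $\sigma_0<\sigma<\sigma_2$. Implied constants may depend on $k$, $\alpha$ and $\varepsilon$. Unless we say otherwise, they do not depend on $q$ or on the function $v$ below.

Fix a smooth function $\psi$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}\psi(2^{-j}y)=1$ for $y>0$. Put
\[
D_N(s)=\sum_p\psi(p/N)p^{-s}\log p-\int_0^\infty\psi(y/N)y^{-s}\,dy.
\]

\begin{lemma}\label{primes}
For $N\ge2$ and $|\sigma|\le3$ we have $D_N(s)\ll N^{1/2+\delta-\sigma}(\log\tau)^{1-\delta}$.
\end{lemma}
\begin{proof}
By \cite[Thm.\ 14.5]{T}, the continuation of $\sum_pp^{-s}\log p$ is $O((\log\tau)^{1-2\delta})$ on $\sigma=1/2+\delta$. Apply Mellin inversion to the sum over $p$ and move to this line. The pole at $1$ contributes the integral in $D_N$.
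\end{proof}

For real $|b|\le1/2$ define
\[
Q_b(z)=1-bz-bz^{k-1}+z^k+\frac{b^2}2\sum_{j\in\{2,k-2\}}z^j,
\]
where the sum has a single term if $k=4$.

\begin{lemma}\label{local}
All roots of $Q_b$ lie on the unit circle, and $-\log Q_b(z)=bz+O(|z|^3)$ for $|z|\le9/10$.
\end{lemma}
\begin{proof}
The real function $e^{-ik\phi/2}Q_b(e^{i\phi})$ differs from $2\cos(k\phi/2)$ by at most $5/4$, so it changes sign $k$ times in $(0,2\pi)$. The second claim follows since $Q_b(z)=e^{-bz}+O(|z|^3)$.
\end{proof}

We next mark the primes that will produce a large error term. Let $x_1$ be a large power of $2$ and let $x_{j+1}=2^{x_j}$. The function $\omega(y)=y^{1/\log\log(y+16)}$ is increasing and submultiplicative for $y\ge1$. Put $m_j=\lfloor x_j^\alpha\omega(x_j)^{-2}\rfloor$. Choose $y_j\in[x_j,3x_j/2]$ such that each of
\[
J_j=(y_j,y_j+x_j^\alpha],\qquad J_j'=(y_j+x_j^\alpha,y_j+2x_j^\alpha]
\]
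contains at least $m_j$ primes. By Selberg's theorem on primes in almost all short intervals \cite{S}, this excludes only a set of $y_j$ of measure $o(x_j)$. Mark $m_j$ primes in each of the two intervals. Set $b_0(p)=1/4$ for the marked primes of $J_j$, $b_0(p)=-1/4$ for those of $J_j'$, and $b_0(p)=0$ for unmarked primes. Then
\begin{equation}\label{seed}
\sum_p|b_0(p)|\omega(p)p^{-\alpha}<\infty.
\end{equation}
Put $B(s)=\sum_pb_0(p)p^{-s}$.

Call $v$ \emph{admissible} if it is holomorphic in $\Omega$, real on the real axis, and satisfies
\begin{gather}
|v(s)|\le\eta\,\tau^{-k(\sigma-\alpha)/2+\theta}\qquad(s\in\Omega),\label{A1}\\
\int_{-\infty}^\infty|v(\sigma_1+it)|^2\tau^{1+\delta}\,dt\le\eta^2.\label{A2}
\end{gather}
By Montel's theorem and Fatou's lemma, these functions form a compact convex set for locally uniform convergence. For admissible $v$ put
\[
r(y)=\frac1{2\pi i}\int_{(\sigma_1)}v(w)y^{w-1}\,dw,\qquad b(p)=b_0(p)+r(p)\log p.
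\]
The function $r$ is real, and $r(y)\ll\eta y^{\sigma_1-1}$ by \eqref{A2}. We fix $\eta>0$ so small that
\begin{equation}\label{small}
|r(p)|\log p\le\tfrac14p^{-\delta}.
\end{equation}
We associate with $v$ the Euler product
\[
F(s)=\prod_pQ_{b(p)}(p^{-s})^{-1}=\sum_na(n)n^{-s},
\]
which satisfies (i) and converges absolutely for $\sigma>\sigma_1$. By Lemma \ref{local}, $\log F=H+\sum b(p)p^{-s}$, where the series $H$ converges absolutely for $\sigma>1/3$.

By \eqref{A1}, $v$ is also integrable on a fixed line $\sigma_3\in(\sigma_1,\sigma_2)$. Hence $r(y)\ll y^{\sigma_3-1}$, and
\begin{equation}\label{inv}
v(s)=\int_0^\infty r(y)y^{-s}\,dy\qquad(\sigma_1<\sigma<\sigma_3).
\end{equation}
Let $\psi_0(y)=\sum_{j\ge0}\psi(2^jy)$ and $E_1(s)=-\int_0^\infty\psi_0(y)r(y)y^{-s}\,dy$. For $N\ge2$ let
\begin{align}
E_N(s)&=\sum_p\psi(p/N)r(p)p^{-s}\log p-\int_0^\infty\psi(y/N)r(y)y^{-s}\,dy\label{EN}\\
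&=\frac1{2\pi i}\int_{(\sigma_1)}v(w)D_N(s+1-w)\,dw.\label{EN2}
\end{align}
Finally, put $f_1=\exp(H+\sum_{N\ge1}E_N)$ and $f=e^Bf_1$.

\begin{lemma}\label{flem}
The function $\log f_1$ is holomorphic and $O((\log\tau)^{1-\delta})$ for $\alpha-\delta/2\le\sigma<\sigma_2$. In particular, $f^{\pm1}\ll\tau^\varepsilon$ for $\alpha\le\sigma<\sigma_2$. Moreover, $F=fe^v$ for $\sigma_1<\sigma<\sigma_2$.
\end{lemma}
\begin{proof}
Lemma \ref{primes}, \eqref{A2} and \eqref{EN2} give
\begin{equation}\label{ENbound}
E_N(s)\ll N^{\alpha-\delta-\sigma}(\log\tau)^{1-\delta}\qquad(N\ge2,\ 0\le\sigma\le2).
\end{equation}
The function $E_1$ is holomorphic and bounded for $0\le\sigma\le(\sigma_1+\sigma_3)/2$. The same holds from there up to $\sigma_2$, since $E_1=\int(1-\psi_0(y))r(y)y^{-s}dy-v$ by \eqref{inv}. The last claim follows on summing \eqref{EN} and using \eqref{inv}.
\end{proof}

For $-1<\sigma<2$ let $X(s)=(4-(s-1/2)^2)^{\beta/2}\log q$. Then $X(s)=X(1-s)$, $|X(s)|\asymp\tau^\beta\log q$ and $\arg X(s)\ll1$. For $-1<\sigma<\sigma_2$ define the holomorphic function
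\begin{equation}\label{Gdef}
G(s)=\frac1{2\pi i}\int_{(\rho)}f(z)X(s)^{z-s}e^{(z-s)^2}\frac{dz}{z-s},\qquad\max(\alpha,\sigma)<\rho<\sigma_2,
\end{equation}
and put $R(s)=\chi(s)G(1-s)$. We move the contour to $\rho=\alpha$, or slightly to the right of this if $\sigma$ is close to $\alpha$. With Stirling's formula, this gives
\begin{align}
G(s)-\mathbf 1_{\sigma>\alpha}f(s)&\ll|X(s)|^{\alpha-\sigma+\varepsilon}&&(0\le\sigma<\sigma_2),\label{Gbound}\\
R(s)&\ll(q\tau^k)^{1/2-\sigma}|X(s)|^{\max(0,\alpha+\sigma-1)+\varepsilon}&&(1/2\le\sigma<\sigma_2).\label{Rbound}
\end{align}
Write $\eta_q=(\log q)^{-1/(2k)}$. Since $\alpha+1/k\ge1-\alpha$, we obtain
\begin{equation}\label{crude}
\frac{|G-f|+|R|}{|f|}\ll\eta_q\,\tau^{-k(\sigma-\alpha)/2+\theta}\qquad(\alpha+1/k\le\sigma<\sigma_2).
\end{equation}
This region contains $\Omega$. For large $q$ we may therefore define, in $\Omega$ and with the principal logarithm,
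\[
\Phi(v)=\log\frac{G+R}{f}.
\]

\begin{lemma}\label{fixed}
Let $q$ be sufficiently large. Then $\Phi$ is continuous on the set of admissible functions, and $\Phi(v)$ is real on the real axis and satisfies \eqref{A1}. If $\Phi(v)=v$, then $F$ is entire and belongs to $\mathcal S_k(q)$. In that case $F=G+R$ for $1-\sigma_2<\sigma<\sigma_2$, and $F(s)\ll\tau^\varepsilon$ for $\sigma\ge1/2$.
\end{lemma}
\begin{proof}
Reality is clear, and \eqref{A1} follows from \eqref{crude}. If $v_n\to v$, then $v_n\to v$ in $L^1(\log\tau\,dt)$ on $\sigma=\sigma_1$, by \eqref{A2}. By dominated convergence the corresponding functions $f$, $G$ and $\Phi(v_n)$ converge pointwise. Vitali's theorem then gives continuity.

If $\Phi(v)=v$, then $F=fe^v=G+R$ for $\sigma_1<\sigma<\sigma_2$. Hence
\[
\gamma(s)F(s)=\gamma(s)G(s)+\gamma(1-s)G(1-s).
\]
The right side is holomorphic and symmetric in $1-\sigma_2<\sigma<\sigma_2$. By reflection, $\gamma F$ is entire, symmetric and of finite order. So $F$ is entire and satisfies (ii).

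Now let $1/2\le\sigma\le\sigma_1$. Write $e^{B(z)}=\sum c_nn^{-z}$, so that $\sum|c_n|\omega(n)n^{-\alpha}<\infty$ by \eqref{seed}. Insert this in \eqref{Gdef} with $\rho=\sigma+\delta/2$, and move the terms with $n\le|X|$ to $\rho=\sigma-\delta/2$. By Lemma \ref{flem},
\begin{align*}
\frac{G(s)}{f(s)}-1&\ll e^{C(\log\tau)^{1-\delta}}\sum_n\frac{|c_n|}{n^\alpha}\min\Big(1,\frac n{|X|}\Big)^{\delta/2}\\
&\ll e^{C(\log\tau)^{1-\delta}}\Big(|X|^{-\delta/4}+\frac1{\omega(|X|^{1/2})}\Big).
\end{align*}
As $|X|\gg\tau^2\log q$, this tends to $0$ uniformly when $q\to\infty$. Thus $R/G$ is holomorphic and of polynomial growth in the strip. It has modulus $1$ on $\sigma=1/2$, and modulus at most $1/2$ on $\sigma=\sigma_1$ by \eqref{crude}. The Phragm\'en--Lindel\"of principle gives $|R/G|<1$ for $1/2<\sigma\le\sigma_1$. Together with the Euler product, this proves (iii).

Finally, $|F|\le2|G|\ll\tau^\varepsilon$ in this strip. For $\sigma>\sigma_1$ the same bound follows from $F=fe^v$ and from absolute convergence.
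\end{proof}

\begin{lemma}\label{coeff}
Let $v$ be admissible and $\alpha+1/k<\rho<\sigma_1$. Suppose that $v$ continues holomorphically to $\rho\le\sigma\le\sigma_1$, that $v\ll\tau^{\alpha-\sigma}$ there, and that $\int|v(\rho+it)|^2dt\ll1$. Then
\[
\sum_{N/2<n\le2N}r(n)^2\ll N^{2\rho-1},
\]
and the series for $\log F$, $F$ and $1/F$ converge absolutely for $\sigma>\rho$.
\end{lemma}
\begin{proof}
The dual form of the mean value theorem \cite[Thm.\ 9.1]{IK} is
\[
\sum_{n\le2N}\Big|\int_{-U}^Ug(t)n^{it}\,dt\Big|^2\ll(N+U)\int_{-U}^U|g(t)|^2\,dt.
\]
In the definition of $r(n)$, move the segment $|\operatorname{Im}w|\le N$ to $\operatorname{Re}w=\rho$. The new vertical segment contributes $O(N^{\rho-1/2})$ to the $\ell^2$ norm over $N/2<n\le2N$. The horizontal segments contribute $O(N^{\rho-1})$ to each $r(n)$. By \eqref{A2}, each remaining range $U<|\operatorname{Im}w|\le2U$ contributes $O(U^{-\delta/2})$ to the $\ell^2$ norm. This proves the bound, and the last claim follows by Cauchy's inequality.
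\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}
Let $k\ge5$. By \eqref{crude} we have $\Phi(v)\ll\eta_q\tau^{-6/5}$ on $\sigma=\sigma_1$, so $\Phi(v)$ satisfies \eqref{A2} for large $q$. Thus $\Phi$ is a continuous map from a non-empty compact convex subset of a locally convex space to itself. By the Schauder--Tychonoff theorem it has a fixed point $v$, and Lemma \ref{fixed} gives an entire $F\in\mathcal S_k(q)$. For the rest of this section, implied constants may depend on $q$ and $v$.

\subsection{Upper bound on $\alpha(F)$}\label{upper}
Let $\rho=\alpha+1/k+\varepsilon$. Since $\beta=k/2$, the bounds \eqref{Gbound} and \eqref{Rbound} show that
\begin{equation}\label{L2}
\frac{G+R}{f}-1\quad\text{is square integrable on }\sigma=\rho.
\end{equation}
The rest of the argument uses only \eqref{L2}, and applies equally when $k=4$.

As $F/f$ has no zeros for $\rho\le\sigma\le\sigma_1$, its logarithm $v$ continues to this strip. By \eqref{crude}, it equals the principal logarithm once $|t|$ is large. Hence Lemma \ref{coeff} applies. Since $\varepsilon$ is arbitrary, we conclude that $\sum|a(n)|n^{-\rho}<\infty$.

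Perron's formula \cite[Lem.\ 3.12]{T} and Lemma \ref{fixed} give
\[
\Delta_F(x)=\frac1{2\pi i}\int_{1/2-ix}^{1/2+ix}F(s)\frac{x^s}s\,ds+O(x^\varepsilon).
\]
Put $T=x^{2/k}$. On the part with $|t|\ge T$, write $F=G+R$, and move the two integrals to $\sigma=\alpha$ and $\sigma=1-\alpha$ respectively. In the regions crossed, \eqref{Gbound} and \eqref{Rbound} give
\[
G(s)x^s\ll x^{\sigma+\varepsilon},\qquad R(s)x^s\ll x^{\sigma+\varepsilon}T^{k(1/2-\sigma)}=x^{1-\sigma+\varepsilon}.
\]
This part therefore contributes $\ll x^{\alpha+2\varepsilon}+x^{1/2+\varepsilon}/T\ll x^{\alpha+2\varepsilon}$.

Move the part with $|t|\le T$ to $\sigma=1-\rho$. By the functional equation, the horizontal segments contribute $O(x^{\rho+\varepsilon}/T)$. On the new line we have $F(s)=\chi(s)\sum a(n)n^{s-1}$, and the series converges absolutely. Stirling's formula and the second derivative test \cite[Lem.\ 4.5]{T}, applied on dyadic ranges, give
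\[
\int_{1-\rho-iT}^{1-\rho+iT}\chi(s)(nx)^s\frac{ds}s\ll(nx)^{1-\rho}T^{k(\rho-1/2)-1/2},
\]
because the last exponent is positive. Summing over $n$ gives $O(x^{\rho-1/k})$. Hence $\alpha(F)\le\alpha$.

\subsection{Lower bound on $\alpha(F)$}\label{lower}
This argument also applies when $k=4$. Let $x=x_j$ be large and let $U=x^\nu$, with $0<\nu\le1/20$ fixed. We claim that
\begin{equation}\label{rest}
\sum_{n\in J_j}\ \sum_{\substack{d\mid n,\ d>U\\ d\text{ not a marked prime of }J_j}}|a(d)|\ll x^{\alpha-c}
\end{equation}
for some $c=c(\nu)>0$.

Since $d\le2x$, any marked prime dividing such a $d$ is at most $2x_{j-1}$. Write $d=uu'u''$ with pairwise coprime factors. Here $u''$ is cube-full, while $u$ and $u'$ are cube-free and composed of unmarked and marked primes respectively. There are $O(x^\varepsilon)$ possibilities for $u'$. As $a(p)=b(p)$ and $a(p^2)=b(p)^2/2$, the bound \eqref{small} gives $a(d)\ll x^\varepsilon u^{-\delta}$. So the terms with $u>U^{1/2}$ contribute $O(x^{\alpha+2\varepsilon}U^{-\delta/2})$.

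The number of $d\le y$ with $u\le U^{1/2}$ is $O(x^\varepsilon U^{1/2}y^{1/3})$, and each such $d$ has at most $x^\alpha/d+1$ multiples in $J_j$. These terms contribute
\[
\ll x^{2\varepsilon}\big(x^\alpha U^{-1/6}+U^{1/2}x^{1/3}\big).
\]
Since $1/3+1/40<3/8\le\alpha$, this proves \eqref{rest}. In particular,
\[
\sum_{n\in J_j}a(n)=\frac{m_j}4+O(x^{\alpha-c})=x^{\alpha-o(1)}.
\]
Hence $\alpha(F)\ge\alpha$, and Theorem \ref{th1} follows.

\subsection{Non-negative coefficients}
Let $\ell\ge5$. We carry out the construction in degree $5$ with $\alpha=1/2$, and use the notation above with $\nu=1/(4\ell)$. By the mean square bound in \eqref{RHbounds}, the points $y_j$ may be chosen so that also
\begin{equation}\label{choice}
\sum_{d\le U}\Big(\Big|\Delta_\ell\Big(\frac{y_j}d\Big)\Big|+\Big|\Delta_\ell\Big(\frac{y_j+x^{1/2}}d\Big)\Big|\Big)\ll x^{1/2-1/(5\ell)}.
\end{equation}
The function $F^*=\zeta^\ell F$ lies in $\mathcal S_{\ell+5}(q)$ and has a pole of order $\ell$. The coefficient of $p^{-ns}$ in $\log F^*$ is at least $(\ell-5)/n$, so $F^*$ has non-negative coefficients.

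We have $\Delta_{F^*}(y)=\sum_{d\ge1}a(d)\Delta_\ell(y/d)$. Consider the increment of this function across $J_j$. By \eqref{choice}, the terms with $d\le U$ contribute $O(x^{1/2-1/(6\ell)})$. For $d>U$, the residues in $\Delta_\ell$ contribute
\[
\ll x^{1/2}\sum_{d>U}\frac{|a(d)|}d\log^\ell(xd)\ll x^{1/2+\varepsilon}U^{-\delta}.
\]
The divisor sums in $\Delta_\ell$ contribute $m_j/4+O(x^{1/2-c+\varepsilon})$, by \eqref{rest}. So the increment is $x^{1/2-o(1)}$. With \eqref{range}, this gives $\alpha(F^*)=1/2$ and proves Theorem \ref{th2}.

\section{Proof of Theorem \ref{th3}}\label{four}
Let $k=4$, and put
\[
\kappa=\frac{1-2\alpha}8,\quad c_0=\frac\kappa{5000},\quad M=\Big\lceil\frac4{c_0}\Big\rceil,\quad\delta=M^{-7},\quad\theta=M\delta,\quad h=\frac{c_0M^3\delta}2.
\]
Thus $\sigma_2=\alpha+1/2+2\kappa$. The bound \eqref{crude} no longer implies \eqref{A2}, so we work in a smaller set. Let $\mathcal K$ consist of the admissible $v$ that can be written as $v_1+v_2$, where $v_1$ is holomorphic and bounded by $1$ in $\Omega$, and
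\begin{equation}\label{A3}
|v_1(\sigma_1+it)|\le\tau^{-1-\theta/2+5\delta},\qquad\Big|\int_Iv_2(\sigma_1\pm it)e^{i\xi t}\,dt\Big|\le T^{-h}.
\end{equation}
The second condition is required for both signs, all $T\ge1$, all intervals $I\subset[T,2T]$ and all $\xi\in\mathbb R$. The set $\mathcal K$ contains $0$ and is convex. It is compact by Montel's theorem. We shall show that $\Phi(\mathcal K)\subset\mathcal K$ for large $q$.

Let $T$ exceed a large constant, and let $\lambda$ be $M^2\delta$ or $M^3\delta$. Put $Y=T^{2-\lambda}$, $Z=T^{2+\lambda}$ and $L=\sum_{N>Z}E_N$. Let $v_*(u)=v(\sigma_1+iu)$ if $T^{1-\lambda}\le|u|\le T^{1+\lambda}$, and $v_*(u)=0$ otherwise. Define
\[
D_*(u)=\mathbf 1_{|u|\le4T^{1+\lambda}}\sum_{Y<N\le Z}D_N(\alpha+1-\sigma_1+iu),\qquad K=\frac1{2\pi}\,v_**D_*.
\]
Lemma \ref{primes} and \eqref{A2} give
\begin{equation}\label{Ksup}
D_*(u)\ll T^{-\delta},\qquad K(t)\ll T^{-\delta}.
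\end{equation}
The next lemma says that, at height $T$, the terms of $f$ with $n$ close to $T^2$ come essentially from $K$ alone. Its proof uses high moments of sums over primes, as in \cite{So}.

\begin{lemma}\label{structure}
Let $v$ be admissible. There is a series $P(s)=\sum c_nn^{-s}$ with
\begin{equation}\label{Pprop}
\sum_n|c_n|n^{-\alpha}\ll T^{\kappa/20},\qquad c_n=0\quad(T^{2-\kappa/2}<n\le T^3),
\end{equation}
that has the following properties for $s=\alpha+it$ and $T/2\le t\le3T$. We have $P(s)\ll T^\varepsilon$, and the root mean square of $f(s)e^{-L(s)}-P(s)e^{K(t)}$ is $O(T^{-c_0\lambda})$.
\end{lemma}

\begin{proof}
We treat the parts of $\log f$ in turn, for $t\asymp T$.

Suppose first that $N\le Y$. The integral in \eqref{EN} equals
\[
\frac1{2\pi i}\int_{(\sigma_1)}v(w)N^{w-s}\widetilde\psi(w-s)\,dw,
\]
where the Mellin transform $\widetilde\psi$ decays rapidly. By \eqref{A1}, for $\alpha\le\sigma\le2$ this is $O((N/T^2)^{1/2-2\delta}T^\theta)$. On $\sigma=\alpha$ the same argument applies to $E_1$. The sum of these terms is $O(T^{-\lambda/4})$.

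Suppose next that $Y<N\le Z$ and $\sigma=\alpha$. At $w=\rho+iu$, with $u_1=|u|+3$, the integrand in \eqref{EN2} is
\[
\ll u_1^{-1+\theta}(N/u_1^2)^{\rho-\alpha-1/2}N^\delta\log(Tu_1).
\]
Move the part with $|u|\le T^{1-\lambda}$ to $\rho=\alpha+1/2-\kappa$, and the part with $|u|\ge T^{1+\lambda}$ to $\rho=\alpha+1/2+\kappa$. These parts, with the horizontal segments, are $O(T^{-\kappa\lambda+2\theta+4\delta})$. Hence
\[
\sum_{Y<N\le Z}E_N(\alpha+it)=K(t)+O(T^{-\kappa\lambda/2})\qquad(T/2\le t\le3T).
\]

Let $B_j$ be the part of $B$ that comes from $J_j\cup J_j'$. Pairing primes of opposite signs gives $B_j(\alpha+it)\ll Tx_j^{\alpha-1}$. So the terms with $x_j>T^{2-\kappa}$ contribute $O(T^{-7\kappa})$. At most one $j$ has $T^{3/2}<x_j\le T^{2-\kappa}$. Put $P_2=e^{B_j}$ for this $j$, and $P_2=1$ if there is none. The series $P_2$ has bounded absolute sum on $\sigma=\alpha$, and has no terms with $2T^{2-\kappa}<n\le T^3$.

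What remains is
\[
A(s)=H(s)+\sum_{x_j\le T^{3/2}}B_j(s)+\sum_{2\le N\le Y}\sum_p\psi(p/N)r(p)p^{-s}\log p,
\]
and we have shown that, on $\sigma=\alpha$,
\begin{equation}\label{factor}
fe^{-L}=e^AP_2e^K\big(1+O(T^{-\kappa\lambda/2})\big).
\end{equation}
By \eqref{ENbound} and the first step, $e^{A(s)}\ll T^\varepsilon$ for $\alpha\le\sigma\le2$ and $t\asymp T$.

We now extend this bound to the left, for most $t$. Write $A=H+\sum_{2\le N\le Y}A_N$, placing $B_j$ in the block $N=x_j$, so that $A_N=\sum_{N/2<p\le2N}g_pp^{-s}$. By \eqref{A1}, Lemma \ref{coeff} applies uniformly with $\rho=\alpha+1/4+\theta$. Thus, for $\sigma\ge\alpha-\lambda/50$,
\[
\sum_pg_p^2p^{-2\sigma}\ll S_N:=N^{\lambda/25}\big(N^{-1/2+3\theta}+\mathbf 1_{N\le T^{3/2}}N^{-3/8}\big).
\]
Let $A_N^*(t)$ be the maximum of $|A_N(\sigma+it')|$ for $\alpha-\lambda/100\le\sigma\le2$ and $|t'-t|\le\log T$. The subharmonicity of $|A_N|^{2m}$ and the mean value theorem for $A_N^m$ give, uniformly for integers $m\ge1$,
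\[
\int_{T/2}^{3T}A_N^*(t)^{2m}\,dt\ll\big(T+(2N)^m\big)(CmS_N)^m\log T.
\]

We use this to bound the measure of the set where $A_N^*(t)>N^{-\lambda/100}(\log T)^{3/4}$. If $N\le T^{1/4}$, take $m=\lfloor\log T/\log(2N\log T)\rfloor$. Since $S_N\ll N^{-1/4}$, the measure is
\[
\ll T(2N\log T)^{-m/5}\log T\ll T^{7/8}.
\]
If $T^{1/4}<N\le Y$, take $m=1$. Since $(1+N/T)S_N\ll N^{-\lambda/8+\lambda/25}$, the measure is $O(TN^{-\lambda/16})$. Therefore $\sum_NA_N^*(t)\ll(\log T)^{3/4}$ outside an exceptional set of measure $O(T^{1-\lambda/70})$.

Write $e^{A(s)}=\sum e_nn^{-s}$, so that $\sum|e_n|/n\ll1$. Let $U=T^{\kappa/40}$ and
\[
V(y)=\frac1{2\pi i}\int_{(1)}y^{-w}e^{w^2}\frac{dw}w,\qquad P_1(s)=\sum_{n\le U^2}e_nV(n/U)n^{-s}.
\]
As $V(y)\ll\min(1,y^{-3})$, we have on $\sigma=\alpha$
\[
P_1(s)=\frac1{2\pi i}\int_{(1)}e^{A(s+w)}U^we^{w^2}\frac{dw}w+O(U^{-1}).
\]
Moving the segment $|\operatorname{Im}w|\le\log T$ to $\operatorname{Re}w=\varepsilon$ shows that $P_1(s)\ll T^{2\varepsilon}$ for $T/2\le t\le3T$. Outside the exceptional set we may move it to $\operatorname{Re}w=-\lambda/100$, which gives $P_1=e^A+O(T^{\varepsilon-\kappa\lambda/4000})$.

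The series $P=P_1P_2$ satisfies \eqref{Pprop}. Both $fe^{-L}$ and $Pe^K$ are $O(T^\varepsilon)$ on the exceptional set, so the lemma follows from \eqref{factor}.
\end{proof}

\begin{lemma}\label{invariant}
If $q$ is sufficiently large, then $\Phi(\mathcal K)\subset\mathcal K$.
\end{lemma}
\begin{proof}
Let $v\in\mathcal K$. It suffices to prove \eqref{A2} and \eqref{A3} for $\Phi(v)$ with the right sides multiplied by $O(\eta_q)$. Bounded $t$ are covered by \eqref{crude}. By symmetry we may take $s=\sigma_1-it$, with $T\le t\le2T$ and $T$ large. By \eqref{Gbound},
\begin{equation}\label{cancel}
\frac{G(s)-f(s)}{f(s)}\ll\eta_qT^{-1-\theta/2+5\delta}.
\end{equation}

Put $\mu=\alpha+\sigma_1-1=1/2-8\kappa-2\delta$, so that $1/5\le\mu<1/2$. Then
\begin{equation}\label{Xi}
|\chi(s)|T^{\beta\mu}\log q\ll\eta_qT^{-1+4\delta+\theta\mu}\le\Xi:=\eta_qT^{-1+\theta/2-12\delta}.
\end{equation}
In the integral \eqref{Gdef} for $G(1-s)$, write $f=f(1-e^{-L})+fe^{-L}$. Take the first term on $\rho=\alpha+1/8$, where it is $O(Z^{-1/8}(|z|+3)^\varepsilon)$ by \eqref{ENbound}. It contributes $O(\Xi T^{-\lambda/10})$ to $R(s)$. Take the second term on $\rho=\alpha$, and apply Lemma \ref{structure} and Minkowski's inequality. We find that $R(s)$ equals
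\begin{equation}\label{Rmain}
\frac{\chi(s)}{2\pi}\int_{|u|\le\log T}P(\alpha+it+iu)e^{K(t+u)}X(s)^{\mu+iu}e^{(\mu+iu)^2}\frac{du}{\mu+iu},
\end{equation}
up to an error of root mean square $O(\Xi T^{-c_0\lambda})$ on $[T,2T]$.

\emph{Verification of \eqref{A2}.} Take $\lambda=M^2\delta$. The decomposition $v=v_1+v_2$ gives $K=K_1+K_2$. By the first part of \eqref{A3}, $K_1\ll T^{-\theta/2+6\delta}$. By the second part, the Fourier transform of $(v_2)_*$ is $O(T^{-h(1-\lambda)})$. Plancherel's theorem and \eqref{Ksup} then show that $K_2$ has root mean square
\[
\ll T^{-1/2}T^{-h(1-\lambda)}\|D_*\|_2\ll T^{-h(1-\lambda)+\lambda/2}\ll T^{-\theta}
\]
on $[T/2,3T]$. So replacing $e^K$ by $1$ in \eqref{Rmain} costs $O(\Xi T^{-\theta/2+7\delta})$ in root mean square.

We may then extend the integral to all real $u$, with negligible error. The $n$th term of $P$ contributes
\[
\chi(s)c_nn^{\mu-\alpha-it}V(n/X)\ll|\chi(s)|\,|X|^\mu\,\frac{|c_n|}{n^\alpha}\min\Big(\frac n{|X|},\frac{|X|}n\Big)^\mu.
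\]
By \eqref{Pprop}, the total is $O(\Xi T^{-\kappa/20})$. Since $c_0\lambda\ge\theta$, we conclude that
\begin{equation}\label{Rmean}
\Big(\frac1T\int_T^{2T}|R(\sigma_1-it)|^2\,dt\Big)^{1/2}\ll\eta_qT^{-1-5\delta}.
\end{equation}
With \eqref{cancel}, this shows that $\Phi(v)$ has root mean square $O(\eta_qT^{-1-\delta})$. Summing over dyadic $T$ gives \eqref{A2}.

\emph{Verification of \eqref{A3}.} Put $v_2'=Re^{-v}/f$ and $v_1'=\Phi(v)-v_2'$. Both are holomorphic and $O(\eta_q)$ in $\Omega$. Expanding the logarithm, and using \eqref{A1} and \eqref{crude}, gives
\[
v_1'(s)=\frac{G(s)-f(s)}{f(s)}+O(\eta_qT^{-3/2}).
\]
So the first condition follows from \eqref{cancel}.

For the second, take $\lambda=M^3\delta$. Say that a function of $t$ has Wiener norm at most $W$ if it is the Fourier transform of a measure of total variation at most $W$. This norm is submultiplicative and invariant under translation. By Lemma \ref{coeff} with $\rho=\alpha+1/4+\theta$, the function $e^{-v}/f=1/F$ has bounded Wiener norm on $\sigma=\sigma_1$. By Plancherel's theorem, \eqref{A2} and \eqref{Ksup}, the Wiener norm of $K$ is
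\[
\ll\|v_*\|_2\|D_*\|_2\ll T^{-(1-\lambda)/2}T^{(1+\lambda)/2}=T^\lambda.
\]
Also $e^K=\sum_{j<M^3}K^j/j!+O(T^{-\lambda})$, by \eqref{Ksup}. Hence, for each $u$, the function
\[
P(\alpha+it+iu)e^{K(t+u)}/F(s)
\]
agrees on $[T,2T]$, up to $O(T^{\varepsilon-\lambda})$, with a function of Wiener norm $\ll T^{\kappa/20+M^3\lambda}\ll T^{1/10}$.

The phase in Stirling's formula for $\chi(s)$ has second derivative of order $1/T$. The size and total variation of $X(s)^{\mu+iu}$ on $[T,2T]$ are $O(e^{C|u|}T^{\beta\mu}\log q)$. So the second derivative test and \eqref{Xi} give, uniformly in $I$ and $\xi$,
\[
\int_I\chi(s)X(s)^{\mu+iu}e^{i\xi t}\,dt\ll e^{C'|u|}\,\Xi\,T^{1/2}.
\]
Combining these facts with \eqref{Rmain}, we obtain
\[
\int_Iv_2'(\sigma_1-it)e^{i\xi t}\,dt\ll\Xi\big(T^{3/5}+T^{1-c_0\lambda}\big)\ll\eta_qT^{\theta/2-2h}\le\eta_qT^{-h},
\]
as required.
\end{proof}

\subsection{Bounds on $\alpha(F)$}
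By Lemma \ref{invariant} and the Schauder--Tychonoff theorem, $\Phi$ has a fixed point in $\mathcal K$. Lemma \ref{fixed} gives an entire $F\in\mathcal S_4(q)$, and Section \ref{lower} gives $\alpha(F)\ge\alpha$. By Section \ref{upper}, it remains to check \eqref{L2} for each $\rho$ slightly larger than $\alpha+1/4$.

The term $(G-f)/f$ is square integrable on $\sigma=\rho$ by \eqref{Gbound}. For $R$, choose $0<\varepsilon<\rho-\alpha-1/4$ and consider
\[
\Psi(s)=R(s)\big(4-(s-1/2)^2\big)^{s-\alpha-1/4-\varepsilon},\qquad1-\alpha\le\sigma\le\sigma_1.
\]
This function is holomorphic and of polynomial growth, and
\[
|\Psi(s)|\asymp|R(s)|\,\tau^{2(\sigma-\alpha-1/4-\varepsilon)}.
\]
It is square integrable on $\sigma=1-\alpha$ by \eqref{Rbound}, and on $\sigma=\sigma_1$ by \eqref{Rmean}. By the $L^2$ form of the three lines theorem, it is square integrable on $\sigma=\rho$. The power of $\tau$ is positive on that line, so Lemma \ref{flem} shows that $R/f$ is square integrable there as well. This proves \eqref{L2} and completes the proof of Theorem \ref{th3}.

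\end{document}
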